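\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{\Alph{ass}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Thresholding and minimizing movements past singularities]{Thresholding and minimizing movements for mean curvature flow: convergence rates past singularities}
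\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the two classical time discretizations of mean curvature flow, in any dimension and without restriction on the singularities of the flow. The error is measured through the level set solution with a $1$-Lipschitz initial datum. For the thresholding scheme of Merriman, Bence and Osher, we compute exactly the largest possible error after $k$ steps of size $h$. It does not depend on the dimension and is asymptotic to $\sqrt{h\log k}$. For the minimizing movements of Almgren, Taylor and Wang, we prove a bound of the same order, which is optimal up to the logarithm. This bound holds for every choice of minimizers and, with the natural mobility, for every anisotropy given by a norm, crystalline ones included.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mean curvature flow moves the boundary of a set with normal velocity equal to minus its mean curvature. Singularities appear in finite time, and the level set method \cite{ES,CGG} continues the motion past them. The set is represented as $\{u(\cdot,t)\le0\}$, where $u$ is the viscosity solution of
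\[
\partial_t u=|Du|\,\dv\frac{Du}{|Du|}.
\]

We consider two ways of discretizing this motion with a time step $h$. The \emph{thresholding} scheme \cite{MBO} runs the heat equation for a time $h$ and then rounds:
\[
E_k=\big\{G_h*\1_{E_{k-1}}\ge\tfrac12\big\}.
\]
The \emph{minimizing movements} scheme \cite{ATW,LS} takes as $E_k$ a minimizer of
\[
F\longmapsto P(F)+\frac1h\int_{F\triangle E_{k-1}}\dist(x,\partial E_{k-1})\,dx,
\]
where $P$ is the perimeter, possibly anisotropic. Our aim is to quantify how far $E_k$ can be from the level set flow at time $kh$, whatever singularities have occurred before.

The qualitative theory is well developed. Convergence of thresholding to the level set flow was proved in \cite{Evans,BG}, and for general kernels in \cite{IPS}. For minimizing movements it was proved in \cite{Chambolle}; see \cite{EGI} for smooth anisotropies. The crystalline case, in which the Wulff shape may have facets, was settled in \cite{CMP,CMNP1}; see also \cite{CMNP2,GP}. For mean convex sets, convergence of the arrival times and of the energies is obtained in \cite{DPL,FL}. These results rest on compactness and give no rate.

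Error estimates are of two kinds. The first compares the scheme with a smooth flow. In this setting the optimal rate $O(h)$ for thresholding is due to Ishii \cite{Ishii}; see also \cite{SY}. The constants depend on derivatives of the curvature and are lost at the first singular time. The second kind is valid for the level set flow, but concerns other approximations: a regularized equation and a finite difference scheme built on it \cite{Deck,Mitake}, or the Allen--Cahn equation \cite{ADM}. Apart from explicit examples, we know of no rate for either of the two schemes above after the onset of singularities, even for mean convex sets.

We provide such rates for both schemes. If $u(\cdot,0)$ is $1$-Lipschitz and $E_0=\{u(\cdot,0)\le0\}$, we show that
\[
\{u(\cdot,kh)<-\epsilon\}\subset E_k\subset\{u(\cdot,kh)\le\epsilon\},
\qquad \epsilon=C\sqrt{h(1+\log k)} .
\]
For thresholding we find the smallest admissible $\epsilon$ for every $k$: the worst case is a flat slab, and the logarithm is necessary. For minimizing movements the constant depends only on the dimension, which allows us to reach crystalline flows. As a consequence, a strictly mean convex set is tracked through its singularities up to a time lag of order $\sqrt{h|\log h|}$.

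The starting point is an idea used by Cecchin \cite{Cecchin} in finite state mean field control, in the tradition of \cite{CL}. There, the Bellman equation of $N$ agents is read as a monotone scheme for the limit equation, and doubling of variables gives the rate $N^{-1/2}$ although the limit is not differentiable. We treat the discrete sets in the same way. Our equation is of second order and singular, however, so a quadratic penalization and a Taylor expansion are not enough. For minimizing movements we make three changes.
\begin{itemize}
\item The distance is penalized by a power of order $\log k$, in place of the fourth power customary in \cite{ES,CGG}. This makes the region of small gradients negligible.
\item Time is doubled, as for implicit schemes in \cite{CLig}, but with the penalization $(\sqrt s-\sqrt t)^2$. This suits data that are only Lipschitz.
\item The consistency error is quadratic in the velocity. We absorb it by the difference between the curvatures of two parallel surfaces, a term which the comparison principle discards.
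\end{itemize}
The proof for thresholding is shorter and owes much to earlier work. Composing a one-dimensional profile with the distance to the flow goes back to \cite{ESS}, and distance functions were applied to thresholding in \cite{BG}. What we add is an even profile, valid up to the front, which makes the comparison exact.

We do not treat several phases, non-Gaussian kernels or general mobilities. For minimizing movements we do not know whether the logarithm can be removed.

Section \ref{sec2} fixes the setting and states the results. Section \ref{sec3} collects the properties of the continuous and discrete flows that we need. The error estimates and their optimality are proved in Section \ref{sec4}.

\section{Main Results}\label{sec2}

\subsection{Notation}

We work in $\R^n$, $n\ge2$, and write $|\cdot|$ for the Euclidean norm and for the Lebesgue measure. The anisotropy is a norm $\phi$ on $\R^n$, and $\|\cdot\|$ is its dual norm. \emph{Distances and Lipschitz constants refer to $\|\cdot\|$.} We set
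\[
W(x,\rho)=\{y:\|y-x\|<\rho\},\qquad P(F)=\int_{\partial^*F}\phi(\nu_F)\,d\mathcal H^{n-1}.
\]

For a measurable set $E$, let $\cl E$ be the closed set of points all of whose neighborhoods meet $E$ in positive measure. The signed distance is
\[
\sd_E=\dist(\cdot,\cl E)-\dist(\cdot,\cl (E^c)).
\]
We call $E$ \emph{trivial} if $E$ or $E^c$ is null. If $E$ is not trivial, then $\sd_E$ is $1$-Lipschitz, $\sd_{E^c}=-\sd_E$, and $\dist(\cdot,\cl E)=(\sd_E)^+$.

The norm $\phi$ is \emph{regular} if, away from the origin, it is smooth and $\phi^2$ has positive definite Hessian. Every norm is a limit of regular ones. For regular $\phi$, the dual norm is regular too. If $w\ne0$ and $p$ is the gradient of $\|\cdot\|$ at $w$, then
\begin{equation}\label{dual}
\phi(p)=1,\qquad D\phi(p)=\frac{w}{\|w\|},\qquad \dv\frac{w}{\|w\|}=\frac{n-1}{\|w\|}.
\end{equation}
We also put $A(p)=\phi(p)D^2\phi(p)$ for $p\neq0$. This matrix is nonnegative, even and $0$-homogeneous in $p$. In the Euclidean case $A(e)=I-e\otimes e$ for unit vectors $e$.

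\subsection{Assumptions}

The data are a measurable set $E_0$ and a function $u_0$ which represents it.

\begin{ass}\label{A}
The function $u_0$ is $L$-Lipschitz for some $L>0$, with $u_0\le0$ on $E_0$ and $u_0\ge0$ on $E_0^c$.
\end{ass}

The signed distance is the typical example. Each scheme requires one further condition.

\begin{ass}\label{B}
Assumption \ref{A} holds and $\phi$ is the Euclidean norm.
\end{ass}

\begin{ass}\label{C}
Assumption \ref{A} holds and one of $E_0$, $E_0^c$ is bounded.
\end{ass}

None of these involves smoothness of $E_0$, convexity or absence of fattening. In Assumption \ref{C} the norm is arbitrary.

\subsection{Discrete flows}

Let $G_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$ and fix $h>0$.

\begin{defn}
A sequence $(E_k)_{k\ge0}$ of measurable sets is:
\begin{itemize}
\item[(i)] a \emph{thresholding sequence} if, for all $k\ge1$,
\[
\{G_h*\1_{E_{k-1}}>\tfrac12\}\subset E_k\subset\{G_h*\1_{E_{k-1}}\ge\tfrac12\};
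\]
\item[(ii)] a \emph{minimizing movement} if one of $E_0$, $E_0^c$ is bounded and, for all $k\ge1$, the set $E_k$ minimizes
\begin{equation}\label{atw}
P(F)+\frac1h\int_{F\triangle E_{k-1}}|\sd_{E_{k-1}}|\,dx
\end{equation}
among the sets $F$ with $F\triangle E_{k-1}$ bounded. If $E_{k-1}$ is trivial, we take $E_k=E_{k-1}$.
\end{itemize}
\end{defn}

Minimizers exist \cite{ATW,LS} but need not be unique. Both notions are preserved by taking complements.

\subsection{Level set flow}

For regular $\phi$, the limit equation is
\begin{equation}\label{mcf}
\partial_t u=\phi(Du)\dv D\phi(Du)=\tr\big(A(Du)D^2u\big),\qquad u(\cdot,0)=u_0.
\end{equation}
Its level sets move with normal velocity $-\phi(\nu)H_\phi$, where $H_\phi$ is the anisotropic mean curvature. The factor $\phi(\nu)$ is called the natural mobility.

An upper semicontinuous function $u$ is a \emph{viscosity subsolution} if the following holds. Whenever $\xi$ is $C^2$ and $u-\xi$ has a local maximum at a positive time, we have there
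\begin{equation}\label{sub}
\partial_t\xi\le\tr\big(A(p)D^2\xi\big),
\end{equation}
with $p=D\xi$ if $D\xi\ne0$, and with some $p\neq0$ if $D\xi=0$. Supersolutions are defined symmetrically. For Lipschitz $u_0$ there is a unique uniformly continuous solution \cite{CGG,GGIS,Giga}.

If $\phi$ is not regular, a \emph{solution} means any locally uniform limit of the solutions $u_j$ associated with $u_0$ and with regular norms $\phi_j\to\phi$. Such limits exist by Lemma \ref{lemflow} below. By \cite{CMNP2}, the limit is the level set solution of the crystalline flow constructed in \cite{CMP,CMNP1}; our proofs do not use this identification.

\subsection{Convergence results}

Let $Z$ be a standard real Gaussian variable. Define $a_0=0$, and let $a_k$ be the median of $|a_{k-1}+Z|$:
\begin{equation}\label{ak}
\mathbb P\big(|a_{k-1}+Z|\ge a_k\big)=\tfrac12 .
\end{equation}
Our first result gives the exact worst-case error of thresholding.

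\begin{thm}\label{thmMBO}
Under Assumption \ref{B}, every thresholding sequence satisfies, for all $k\ge1$,
\begin{equation}\label{estMBO}
\{u(\cdot,kh)<-\epsilon\}\subset E_k\subset\{u(\cdot,kh)\le\epsilon\},
\qquad \epsilon=L\sqrt{2h}\,a_k .
\end{equation}
For every $n$, $h$ and $k$, this fails for some data if $\epsilon$ is replaced by any smaller number. Moreover, $2a_k^2=\log(2k)+o(1)$ as $k\to\infty$.
\end{thm}

At a fixed positive time, the optimal error is thus $(1+o(1))L\sqrt{h|\log h|}$. The second result concerns minimizing movements.

\begin{thm}\label{thmATW}
Under Assumption \ref{C}, every minimizing movement satisfies, for all $k\ge1$,
\begin{equation}\label{estATW}
u(\cdot,kh)\le\epsilon\ \text{ on }\cl E_k,\qquad u(\cdot,kh)\ge-\epsilon\ \text{ on }\cl(E_k^c),
\qquad \epsilon=60L\sqrt{nh(4+\log k)} .
\end{equation}
For the Euclidean norm and every $n$, $h$ and $k$, this fails for some data if $\epsilon$ is replaced by a number smaller than $L\sqrt h/4$.
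\end{thm}

\begin{rem}
The set $\{u(\cdot,t)=0\}$ may have interior points, so in general there is no single limiting set with which to compare $E_k$. Estimates \eqref{estMBO} and \eqref{estATW} are the natural substitute, and they are equivalent to uniform bounds on level set functions. For instance, run the scheme from each set $\{u_0\le c\}$, call the result $E_k(c)$, and let $u_h(x,k)=\inf\{c:x\in E_k(c)\}$. Applying \eqref{estMBO} to $u_0-c$ gives $|u_h(\cdot,k)-u(\cdot,kh)|\le\epsilon$ on $\R^n$. The same holds for minimizing movements, with $\cl E_k(c)$ in place of $E_k(c)$, if the sublevel sets of $u_0$ are bounded.
\end{rem}

For mean convex sets, the theorems give an estimate on the sets themselves.

\begin{cor}\label{cor}
Let $\phi$ be the Euclidean norm and let $E_0$ be the closure of a bounded open set whose boundary is smooth with positive mean curvature. Take $u_0=\sd_{E_0}$ and $K_t=\{u(\cdot,t)\le0\}$. There are $C,\epsilon_0>0$, depending only on $E_0$, with the following property. For either scheme, with $\epsilon$ as in the corresponding theorem,
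\[
K_{kh+C\epsilon}\subset E_k\subset K_{kh-C\epsilon}
\]
up to null sets, whenever $\epsilon\le\epsilon_0$ and $kh\ge C\epsilon$.
\end{cor}

\section{Properties of the Flows}\label{sec3}

\subsection{Viscosity solutions}

Let $\phi$ be regular. We use the following standard facts; see \cite{CGG,GGIS,Giga}.
\begin{itemize}
\item[(V1)] The comparison principle holds between uniformly continuous subsolutions and supersolutions. Locally uniform limits of solutions are solutions.
\item[(V2)] Composition with a continuous nondecreasing function preserves subsolutions and supersolutions. If $u$ is a solution, so is $-u$, and the indicator function of $\{(x,t):u(x,t)\ge c\}$ is a subsolution.
\item[(V3)] The function $(\|x\|^2+2(n-1)t)^{1/2}$, which describes shrinking Wulff shapes, is a solution.
\end{itemize}

\begin{lem}\label{lemflow}
If $u_0$ is $L$-Lipschitz, so is $u(\cdot,s)$ for every $s$. Moreover, for $0\le s'\le s$,
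\begin{equation}\label{cone}
u(y,s)\le\max\Big\{u(y',s'):\|y'-y\|\le\sqrt{2(n-1)(s-s')}\Big\}.
\end{equation}
In particular, $|u(y,s)-u(y,s')|\le L\sqrt{2(n-1)(s-s')}$.
\end{lem}

\begin{proof}
The first claim follows by comparing $u$ with its translates. Let $\rho$ be the radius in \eqref{cone} and $M$ the maximum. By (V2) and (V3), the function
\[
M+L\Big(\big(\|x-y\|^2+2(n-1)(t-s')\big)^{1/2}-\rho\Big)^+
\]
is a solution for $t\ge s'$. It lies above $u$ at $t=s'$ and equals $M$ at $(y,s)$, so (V1) gives \eqref{cone}. The last claim follows by applying \eqref{cone} to $u$ and to $-u$.
\end{proof}

\subsection{Minimizing movements as a monotone scheme}

The next lemma contains all that we need about a single minimization. Both statements are classical in substance \cite{ATW,Chambolle}; we prove them in order to have constants independent of $\phi$.

\begin{lem}\label{lemstep}
Let $\phi$ be regular, $(E_k)$ a minimizing movement, and $k\geq1$ such that $E_{k-1}$ is not trivial. Let $x\in\cl E_k$. Then:
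\begin{itemize}
\item[(i)] $\dist(x,\cl E_{k-1})\le2\sqrt{nh}$;
\item[(ii)] if $\chi$ is smooth near $x$, $D\chi(x)\ne0$, and the restriction of $\chi$ to $\cl E_k$ has a local maximum at $x$, then
\[
h\dv D\phi(D\chi)(x)\le-\sd_{E_{k-1}}(x).
\]
\end{itemize}
\end{lem}

\begin{proof}
Write $F=E_k$ and $g=\sd_{E_{k-1}}$. Consider an open set $U$, a continuous function $\chi$ on $U$, a level $\tau$ and a $C^1$ vector field $z$ on $U$ such that:
\begin{itemize}
\item $\cl F\cap U\cap\{\chi\ge\tau\}$ is compact;
\item $\chi$ is smooth with nonzero gradient near $\{\chi=\tau\}$, and $\mathcal H^{n-1}(\partial^*F\cap\{\chi=\tau\})=0$;
\item $\|z\|\le1$ on $\{\chi\ge\tau\}$, and $z=D\phi(D\chi)$ on $\{\chi=\tau\}$.
\end{itemize}
The condition on $\partial^*F$ excludes only countably many levels. Let $S=F\cap U\cap\{\chi>\tau\}$, and let $F^{(1)}$ be the set of points where $F$ has density one. The formulas for the reduced boundary of an intersection \cite[Thm.~16.3]{Maggi} and the divergence theorem give
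\[
P(F)-P(F\setminus S)=\int_{\partial^*F\cap U\cap\{\chi>\tau\}}\phi(\nu_F)\,d\mathcal H^{n-1}-\int_{F^{(1)}\cap U\cap\{\chi=\tau\}}\frac{\phi(D\chi)}{|D\chi|}\,d\mathcal H^{n-1}\ \ge\int_S\dv z .
\]
By minimality, the left-hand side is at most $-h^{-1}\int_Sg$. Hence
\begin{equation}\label{calib}
\int_S(h\dv z+g)\le0 .
\end{equation}

For (i), suppose that $g(x)>2\sqrt{nh}$. Choose an admissible radius $\rho$ close to $g(x)/2$, so that $\rho(g(x)-\rho)>nh$. Take $U=\R^n$, $\chi(y)=-\|y-x\|$, $\tau=-\rho$ and $z(y)=(x-y)/\rho$; the condition on $z$ holds by \eqref{dual}. The integrand in \eqref{calib} is at least $-nh/\rho+g(x)-\rho>0$. Thus $F\cap W(x,\rho)$ is null, which contradicts $x\in\cl F$.

For (ii), subtract $|\cdot-x|^4$ from $\chi$ to make the maximum strict. Take for $U$ a small ball around $x$, and let $z=D\phi(D\chi)$. As $\tau\uparrow\chi(x)$, the sets $S$ have positive measure and shrink to $x$. Dividing \eqref{calib} by $|S|$ and passing to the limit proves the claim.
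\end{proof}

\subsection{Approximation of the anisotropy}

The following lemma will reduce Theorem \ref{thmATW} to regular norms. The time step is fixed, and no uniformity in $h$ is needed.

\begin{lem}\label{lemapprox}
Let $(E_k)$ be a minimizing movement for a norm $\phi$, with $E_0$ not trivial. Let $\phi_j\to\phi$ be regular norms and $\delta>0$. For each $j$, let $(E^j_k)$ be a minimizing movement for $\phi_j$ with $E_0^j=\{\sd_{E_0}<\delta\}$. Then, for every $k$, we have $\cl E_k\subset\cl E_k^j$ for all large $j$.
\end{lem}

\begin{proof}
We prove by induction that there is $\delta_k>0$ such that, for all large $j$,
\begin{equation}\label{ind}
\dist\big(\cl E_k,\cl((E_k^j)^c)\big)\ge\delta_k .
\end{equation}
For $k=0$ we take $\delta_0=\delta$. Assume \eqref{ind} at step $k-1$ and put $\eta=\delta_{k-1}$. There is nothing to prove if $E_k$ is null, nor for those $j$ for which $E^j_{k-1}$ has null complement. We may therefore assume that $E_{k-1}$ and $E^j_{k-1}$ are not trivial.

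Write $F=E_k$, $F_j=E_k^j$, $F^v=F+v$ and $g=\sd_{E_{k-1}}$. Let $P_j$ be the perimeter associated with $\phi_j$, and let $g_j$ be the signed distance to $E^j_{k-1}$ in the dual norm of $\phi_j$.

\emph{Step 1}. By Lemma \ref{lemstep}(i), applied to the sets or to their complements, there is a fixed ball $B$ outside which $E^j_{k-1}$, $F_j$ and $F^v$, for $\|v\|\le\eta$, are either all empty or all full, up to null sets. Hence the functions $g_j$ are locally bounded, uniformly in $j$. Comparing $F_j$ with $\emptyset$ or $\R^n$ in \eqref{atw} shows that $P_j(F_j)$ is bounded.

The induction hypothesis gives $\sd_{E^j_{k-1}}\le g-\eta$. Thus, for large $j$,
\[
g_j\le g(\cdot-v)-\eta/4\quad\text{on }B,\qquad\text{whenever }\|v\|\le\eta/2 .
\]
The minimality of $F_j$ and of $F^v$ yields
\[
P_j(F_j)-P_j(F_j\cup F^v)\le\frac1h\int_{F^v\setminus F_j}g_j,\qquad
P(F^v)-P(F^v\cap F_j)\le-\frac1h\int_{F^v\setminus F_j}g(\cdot-v).
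\]
Replacing $P_j$ by $P$ costs $o(1)$, because the perimeters are bounded. Since $P$ is submodular, the sum of the left-hand sides is then at least $-o(1)$. We conclude that
\begin{equation}\label{meas}
\sup_{\|v\|\le\eta/2}|F^v\setminus F_j|\longrightarrow0 .
\end{equation}

\emph{Step 2}. Suppose that \eqref{ind} fails with $\delta_k=\eta/8$ along a subsequence. Then there are $x_j\in\cl(F_j^c)$ and $x_j'\in\cl F$ with $\|x_j-x_j'\|<\eta/8$, and these points stay bounded.

We use the usual density estimate. Let $V(\rho)>0$ be the measure of the part of $F_j^c$ in the Euclidean ball of center $x_j$ and radius $\rho\le1$. Compare $F_j$ with its union with this ball and apply the isoperimetric inequality. This gives $V^{(n-1)/n}\le C(V'+V)$ for a.e.\ $\rho$, with $C$ independent of $j$. For small $\rho$ the last term can be absorbed, and integration gives $V(\rho)\ge c\rho^n$. Now
\[
\int_{\|v\|<\eta/2}|F^v\setminus F_j|\,dv=\int_{F_j^c}|F\cap W(y,\eta/2)|\,dy\ \ge\ |W(x_j,\eta/8)\setminus F_j|\;|F\cap W(x_j',\eta/4)| .
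\]
The first factor on the right is bounded below by the density estimate. The second is bounded below because it is a positive continuous function of $x_j'\in\cl F$. This contradicts \eqref{meas}.
\end{proof}

\section{Convergence Results}\label{sec4}

Both schemes are invariant under complementation, and \eqref{mcf} is invariant under $u\mapsto-u$. It is therefore enough to bound $u$ from above on $E_k$, using only that $u_0\le0$ on $E_0$. Dividing $u$ by $L$ and rescaling space and time parabolically, we may also fix $L$ and $h$.

\subsection{Thresholding}

Here $\phi$ is Euclidean. We take $L=1$ and $h=1/2$, so that $G_h$ is the standard Gaussian density. For $r\ge0$ and $d>0$, let
\[
q(r,d)=\mathbb P(|r+Z|\ge d).
\]
This function is continuous, strictly increasing in $r$ and strictly decreasing in $d$. The next lemma compares one step of the scheme with one step for a slab.

\begin{lem}\label{lemheat}
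Let $u$ be a solution with Lipschitz initial datum, let $c\in\R$, and put $\Omega_t=\{u(\cdot,t)\ge c\}$. If $E$ is measurable and $\dist(E,\Omega_0)\ge d>0$, then
\[
G_h*\1_E(x)\le q(|x-y|,d)\qquad\text{for all }x\in\R^n,\ y\in\Omega_h .
\]
\end{lem}

\begin{proof}
Let $Q_0:\R\to[0,1]$ be even, Lipschitz and nondecreasing on $[0,\infty)$, with $Q_0(0)=0$ and $Q_0=1$ on $[d,\infty)$. Let $Q$ be the bounded solution of $Q_t=Q_{rr}$ with datum $Q_0$. For $t>0$ it is smooth and even, and $Q_r>0$ when $r>0$. Let $v$ be the bounded solution of the heat equation in $\R^n$ with datum $Q_0(\dist(\cdot,\Omega_0))\ge\1_E$. We claim that
\begin{equation}\label{vQ}
v(x,t)\le Q(|x-y|,t)\qquad\text{for all }x\in\R^n,\ t\ge0,\ y\in\Omega_t .
\end{equation}
The lemma follows by letting $Q_0$ decrease to $\1_{\{|r|\ge d\}}$.

Suppose that \eqref{vQ} fails. For small $\eta>0$, let $w=v-\eta(|x|^2+2nt)$, which still solves the heat equation. Then
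\[
w(x,t)-Q(|x-y|,t)-\eta t
\]
has a positive supremum over $x\in\R^n$, $t\ge0$ and $y\in\Omega_t$. We have $0\le v,Q\le1$, and $Q(r,t)\to1$ as $r\to\infty$, uniformly for bounded $t$. Hence the supremum is attained at some $(x,y,t)$, and $t>0$ because \eqref{vQ} holds initially.

Let $r=|x-y|$. If $r>0$, maximality in $x$ gives $Dw(x,t)=Q_r(r,t)e\neq0$, where $e=(x-y)/r$, and
\begin{equation}\label{wee}
D^2w(x,t)e\cdot e\le Q_{rr}(r,t).
\end{equation}
If $r=0$, then $Dw(x,t)=0$ and \eqref{wee} holds for every unit vector $e$.

Next, we move the two points together. The function
\[
\chi(y',t')=w(y'+x-y,t')-Q(r,t')-\eta t'
\]
attains its maximum over $\{u\ge c\}$ at $(y,t)$. Thus $\1_{\{u\ge c\}}+\chi$ has a local maximum there. By (V2) and \eqref{sub} with $\xi=-\chi$, we obtain
\[
w_t-Q_t-\eta\ \ge\ \Delta w-D^2w\,e\cdot e ,
\]
with $e$ as above if $r>0$, and for some unit vector $e$ if $r=0$. Since $w_t=\Delta w$ and $Q_t=Q_{rr}$, this contradicts \eqref{wee}.
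\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMBO}]
\emph{Step 1}. Fix $k$ and $c>a_k$, and let $\Omega_t=\{u(\cdot,t)\ge c\}$. We show by induction that
\[
d_j:=\dist(E_j,\Omega_{jh})>a_{k-j},\qquad 0\le j\le k,
\]
the distance being infinite if one of the sets is empty. Since $u_0$ is $1$-Lipschitz and nonpositive on $E_0$, we have $d_0\ge c$.

Assume the claim for $j-1$, and pick a finite $d$ with $a_{k-j+1}<d\le d_{j-1}$. For $x\in E_j$ and $y\in\Omega_{jh}$, Lemma \ref{lemheat} gives $q(|x-y|,d)\ge1/2$. On the other hand, \eqref{ak} gives
\[
q(a_{k-j},d)<q(a_{k-j},a_{k-j+1})=\tfrac12 .
\]
By continuity and monotonicity of $q(\cdot,d)$, it follows that $d_j>a_{k-j}$.

For $j=k$ we obtain $u(\cdot,kh)<c$ on $E_k$. Letting $c\downarrow a_k$ proves \eqref{estMBO}.

\emph{Step 2}. Take $u_0(x)=a_k-|x_1|$ and $E_0=\{|x_1|\ge a_k\}$. A Lipschitz function of $x_1$ alone is a stationary solution of \eqref{mcf}, so $u(0,kh)=a_k$. By \eqref{ak}, the sets $E_j=\{|x_1|\ge a_{k-j}\}$, $j\le k$, are the first steps of a thresholding sequence. In particular $0\in E_k=\R^n$, so $\epsilon$ cannot be decreased.

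\emph{Step 3}. Let $\Phi$ be the distribution function of $Z$, and let $e_k=a_{k+1}-a_k$. Then \eqref{ak} reads
\[
\Phi(e_k)-\tfrac12=\Phi(-2a_k-e_k).
\]
Hence $e_k>0$. If $(a_k)$ were bounded, the left-hand side would tend to zero and the right-hand side would not; so $a_k\to\infty$. The same identity gives $e_k=O(e^{-2a_k^2})$, and then $e_k\sim e^{-2a_k^2}/(2a_k)$ by the Gaussian tail asymptotics. Therefore
\[
e^{2a_{k+1}^2}-e^{2a_k^2}\sim4a_ke_k\,e^{2a_k^2}\longrightarrow2,
\]
so that $e^{2a_k^2}\sim2k$.
\end{proof}

\subsection{Minimizing movements}

We first treat regular norms, with $L=h=1$.

\begin{prop}\label{propreg}
Let $\phi$ be regular and let $(E_k)$ be a minimizing movement with step $1$. Let $u_0$ be $1$-Lipschitz, with $u_0\le0$ on $E_0$. Then, for every $K\ge1$,
\[
u(\cdot,K)\le60\sqrt{n(4+\log K)}\qquad\text{on }\cl E_K .
\]
\end{prop}

\begin{proof}
Write $C_k=\cl E_k$. We may assume that $C_K\neq\emptyset$, so that none of $C_0,\dots,C_K$ is empty.

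\emph{Step 1}. We set up the doubling of variables. Let
\[
m=4+\log K,\qquad r_0=\sqrt{6nm},\qquad R=6r_0,\qquad N=4(n-1),
\]
and define
\[
\psi(r)=\frac Rm\Big(\frac rR\Big)^m,\qquad
B_k(s)=\frac NR\big(\sqrt s-\sqrt k\big)^2+b_k,\qquad
b_k=2R+\frac{kR}K+\frac{2N}R\sum_{i=1}^k\frac1i .
\]
For $x\in C_k$, $y\in\R^n$ and $s\ge0$, put
\[
\Theta_k(x,y,s)=u(y,s)-\psi(\|y-x\|)-B_k(s).
\]
We shall prove that $\Theta_k\le0$ for $0\le k\le K$. Taking $y=x$ and $s=k=K$ then gives, on $C_K$,
\[
u(\cdot,K)\le b_K\le3R+\frac{8nm}R\le4R\le60\sqrt{nm}.
\]

By Lemmas \ref{lemflow} and \ref{lemstep}(i),
\begin{equation}\label{growth}
u(y,s)\le2k\sqrt n+\|y-x\|+\sqrt{2(n-1)s}\qquad\text{for }x\in C_k .
\end{equation}
Since $r-\psi(r)\le R$ and $\sqrt{2(n-1)s}-Ns/R\le R/8$, it follows that $\Theta_0\le0$. From now on we assume that $\Theta_{k-1}\le0$ and $\sup\Theta_k>0$ for some $1\le k\le K$, and we seek a contradiction.

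\emph{Step 2}. On the set $\{\Theta_k>0\}$, both $\|y-x\|$ and $s$ are bounded, by \eqref{growth}. If $E_0$ is bounded, so is $C_k$. If $E_0^c$ is bounded, then $u(y,s)>0$ and \eqref{cone} force $y$ to lie within a bounded distance of $E_0^c$. In either case $\Theta_k$ attains its maximum at some point $(x,y,s)$. Set
\[
r=\|y-x\|,\qquad \mu=\psi'(r)=(r/R)^{m-1},\qquad \lambda=\sqrt{s/k}.
\]
Moving $y$ towards $x$ and using the Lipschitz bound on $u$, we find $\mu\le1$. Hence
\begin{equation}\label{mur}
r\le R,\qquad R\mu\le r .
\end{equation}

The function $\Psi(w)=\psi(\|w\|)$ is $C^2$, and its first two derivatives vanish at the origin. If $r>0$, let $p$ be the gradient of $\|\cdot\|$ at $y-x$ and let $\kappa=(n-1)/r$. By \eqref{dual},
\begin{equation}\label{tracePsi}
D\Psi(y-x)=\mu p,\qquad \tr\big(A(p)D^2\Psi(y-x)\big)=\mu\kappa .
\end{equation}
If $s>0$, we may use $\Psi(\cdot-x)+B_k$ as a test function in \eqref{sub}. With the convention $\mu\kappa=0$ when $r=0$, this gives
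\begin{equation}\label{Bs}
B_k'(s)=\frac NR\Big(1-\frac1\lambda\Big)\le\mu\kappa\le\frac{n-1}R .
\end{equation}
Therefore $\lambda\le4/3$, and this is also true if $s=0$.

\emph{Step 3}. We now distinguish two cases, according to the size of $r$.

\textbf{First case: $r<r_0$.} Here the penalization is so flat that crude bounds suffice. Let $s'=\lambda^2(k-1)$, so that $s-s'=\lambda^2$. By Lemma \ref{lemstep}(i) and \eqref{cone}, there are $x'\in C_{k-1}$ and $y'\in\R^n$ such that
\[
\|x'-x\|\le2\sqrt n,\qquad \|y'-y\|\le\lambda\sqrt{2(n-1)}\le2\sqrt n,\qquad u(y',s')\ge u(y,s).
\]
Since $4\sqrt n\le r_0$, we have $\|y'-x'\|\le2r_0=R/3$. Consequently,
\[
\psi(\|y'-x'\|)\le R\,3^{-m}<\frac RK\le\frac NR(1-\lambda)^2+b_k-b_{k-1}=B_k(s)-B_{k-1}(s').
\]
Thus $\Theta_{k-1}(x',y',s')>u(y,s)-B_k(s)>0$, contrary to our assumption.

\textbf{Second case: $r\ge r_0$.} This case takes up the rest of the proof. The point $x$ is a nearest point of $C_k$ to $y\neq x$, so $E_k$ and $E_{k-1}$ are not trivial. Define
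\[
\sigma=\sd_{E_{k-1}}(x),\qquad \gamma=\frac{N(1-\lambda)}{R\mu}.
\]
One may think of $\sigma$ as the outward velocity of the discrete flow at $x$, and of $\gamma$ as the velocity imposed by the time penalization. The assumption $r\ge r_0$ gives
\begin{equation}\label{small}
\frac{m\kappa}r\le\frac16 .
\end{equation}
Apply Lemma \ref{lemstep}(ii) with $\chi=-\|y-\cdot\|$. By \eqref{dual} we get
\begin{equation}\label{sigmakappa}
\sigma\le\kappa .
\end{equation}

\emph{Step 4}. We use the previous time step to bound $\sigma$ from below. Since $\dist(y,C_{k-1})\le(r+\sigma)^+$ and $\Theta_{k-1}\le0<\Theta_k(x,y,s)$, we have
\[
\psi\big((r+\sigma)^+\big)-\psi(r)>B_k(s)-B_{k-1}(s).
\]
Moreover,
\[
2\sqrt s\big(\sqrt k-\sqrt{k-1}\big)=\lambda\Big(1+\frac1{(\sqrt k+\sqrt{k-1})^2}\Big)\le\lambda+\frac2k ,
\]
and hence
\[
B_k(s)-B_{k-1}(s)\ge\frac NR\Big(1-\lambda-\frac2k\Big)+b_k-b_{k-1}\ge\mu\gamma .
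\]
Now $\psi(r)=r\mu/m$ and $\psi((r+\sigma)^+)\le\psi(r)e^{m\sigma/r}$. We conclude that
\begin{equation}\label{expo}
e^{m\sigma/r}>1+\frac{m\gamma}r .
\end{equation}

By \eqref{small} and \eqref{sigmakappa}, the left-hand side of \eqref{expo} is at most $1+2m\kappa/r$. Thus $\gamma<2\kappa$, and \eqref{mur} gives
\[
1-\lambda=\frac{\gamma R\mu}N<\frac{2\kappa r}N=\frac12 .
\]
In particular $s>0$. We may therefore use \eqref{Bs}, in which $B_k'(s)=-\mu\gamma/\lambda$, to obtain $\gamma\ge-\lambda\kappa$. Altogether $|\gamma|\le2\kappa$, so that $|m\gamma/r|\le1/3$. Taking logarithms in \eqref{expo} and using $\log(1+z)\ge z-z^2$ for $z\ge-1/2$, we arrive at
\begin{equation}\label{lower}
\sigma>\sigma_*:=\gamma-\frac{m\gamma^2}r .
\end{equation}
The last term is the consistency error of the scheme.

\emph{Step 5}. We now compare the curvatures at $x$ and at $y$. Apply the theorem on sums \cite[Thm.~3.2]{CIL} to the zero function on the closed set $C_k$ and to $u$ on $\R^n\times(0,\infty)$. For every $\eta>0$ it provides symmetric $n\times n$ matrices $X$ and $Y$ with the following properties.
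\begin{itemize}
\item The pair $(-\mu p,X)$ belongs to the closed second order superjet at $x$ of the zero function, relative to $C_k$.
\item The closed second order superjet of $u$ at $(y,s)$ contains an element with gradient $(\mu p,B_k'(s))$ and with spatial Hessian block $Y$.
\item For all $\alpha,\beta\in\R$ and $\zeta\in\R^n$, with a constant $C$ independent of $\eta$,
\begin{equation}\label{sums}
\alpha^2X\zeta\cdot\zeta+\beta^2Y\zeta\cdot\zeta\le(\alpha-\beta)^2D^2\Psi(y-x)\zeta\cdot\zeta+C\eta(\alpha^2+\beta^2)|\zeta|^2 .
\end{equation}
\end{itemize}
Since $\mu p\neq0$, the subsolution property gives $\tr(A(p)Y)\ge B_k'(s)=-\mu\gamma/\lambda$.

Next, let $(p',X')$, with $p'\ne0$, be a superjet of the zero function at a point $x'\in C_k$. For any $\eta'>0$, the function
\[
\chi(z)=-p'\cdot(z-x')-\tfrac12(X'+\eta'I)(z-x')\cdot(z-x')
\]
has a local maximum on $C_k$ at $x'$. Lemma \ref{lemstep}(ii), followed by $\eta'\to0$, gives $\tr(A(p')X')\ge\phi(p')\sd_{E_{k-1}}(x')$. Passing to the closed superjet, we obtain $\tr(A(p)X)\ge\mu\sigma$.

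Sum \eqref{sums} over the columns $\zeta$ of $A(p)^{1/2}$ and insert these two bounds together with \eqref{tracePsi}. Dividing by $\mu$ and letting $\eta\to0$, we find
\[
\alpha^2\sigma-\beta^2\frac\gamma\lambda\le\kappa(\alpha-\beta)^2\qquad\text{for all }\alpha,\beta\in\R .
\]
The discriminant condition for this quadratic form is
\begin{equation}\label{riccati}
(\kappa-\sigma)\Big(\kappa+\frac\gamma\lambda\Big)\ge\kappa^2,
\end{equation}
and both factors are positive.

\emph{Step 6}. By \eqref{lower}, inequality \eqref{riccati} becomes strict when $\sigma$ is replaced by $\sigma_*$. Expanding it and multiplying by $\lambda/\kappa$, we get
\[
0>\lambda\sigma_*-\gamma+\frac{\sigma_*\gamma}\kappa
=(\lambda-1)\gamma+\frac{\gamma^2}\kappa-\frac{m\gamma^2}r\Big(\lambda+\frac\gamma\kappa\Big).
\]
By \eqref{mur}, we have $(\lambda-1)\gamma=-\gamma^2R\mu/N\ge-\gamma^2r/N$. Also $\lambda+\gamma/\kappa\le4$. Therefore
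\[
0>\gamma^2\Big(\frac{3r}{4(n-1)}-\frac{4m}r\Big).
\]
The bracket is positive because $r^2\ge6nm$. This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmATW}]
\emph{Step 1}. For regular $\phi$, estimate \eqref{estATW} follows from Proposition \ref{propreg} by scaling and complementation. If $E_0$ is trivial, it follows directly from the comparison principle.

Now let $\phi$ be arbitrary and $E_0$ not trivial. Let $u=\lim u_j$ for regular norms $\phi_j\to\phi$. In the dual norm of $\phi_j$, the function $u_0$ is $L_j$-Lipschitz with $L_j\to L$. Fix $\delta>0$ and take $(E_k^j)$ as in Lemma \ref{lemapprox}. Since $u_0-L\delta\le0$ on $E_0^j$, Proposition \ref{propreg} gives
\[
u_j(\cdot,kh)\le L\delta+60L_j\sqrt{nh(4+\log k)}\qquad\text{on }\cl E_k^j .
\]
For large $j$, this set contains $\cl E_k$. Letting $j\to\infty$ and then $\delta\to0$ proves the first half of \eqref{estATW}. The second half follows by taking complements.

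\emph{Step 2}. For the lower bound, let $\phi$ be Euclidean, $L=1$ and $a=\sqrt h/2$. Write $x=(x_1,x')$ and, for $\ell>0$, take
\[
u_0(x)=\max\{|x_1|-a,\ |x'|-\ell\},\qquad E_0=\{u_0\le0\}.
\]
Up to a constant, the functional \eqref{atw} at the first step is $P(F)+h^{-1}\int_F\sd_{E_0}$. Let $S=\{|x_1|<a\}$. Applying the divergence theorem to the field $\max\{-1,\min\{x_1/a,1\}\}\,e_1$ gives $P(F)\ge|F\cap S|/a$. Moreover, $\sd_{E_0}\ge-a\1_S$. As $1/a>a/h$, the functional is positive unless $F$ is null. Hence $E_k$ is null for every $k\ge1$, and $0\in\cl(E_k^c)$.

As $\ell\to\infty$, Lemma \ref{lemflow} and (V1) show that $u$ converges locally uniformly to the stationary solution $|x_1|-a$. For given $k$ and large $\ell$, we thus have $u(0,kh)\le-a/2=-\sqrt h/4$.
\end{proof}

\subsection{Mean convex sets}

It remains to convert an error in the level into an error in time.

\begin{proof}[Proof of Corollary \ref{cor}]
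Choose $\delta,c>0$ such that $u_0$ is smooth and $\Delta u_0\ge c$ on $\{|u_0|<3\delta\}$. Since $|Du_0|=1$ there, $u_0+ct$ is a classical subsolution in that region. Let $\theta$ be the truncation to $[-\delta,\delta]$. By (V2), the function $\theta(u_0+ct)$ is a subsolution on all of $\R^n$ as long as $ct\le\delta$. Comparison gives $\theta(u(\cdot,\tau))\ge\theta(u_0+c\tau)$ for $c\tau\le\delta$. A second comparison gives
\[
\theta\big(u(\cdot,t+\tau)\big)\ge\theta\big(u(\cdot,t)+c\tau\big)\qquad\text{for all }t\ge0 .
\]
Take $\epsilon\le\epsilon_0:=\delta/2$ and $\tau=2\epsilon/c$. Then, for $t\ge\tau$,
\[
K_{t+\tau}\subset\{u(\cdot,t)<-\epsilon\},\qquad \{u(\cdot,t)\le\epsilon\}\subset K_{t-\tau} .
\]
With $t=kh$ and $C=2/c$, the claim follows from Theorems \ref{thmMBO} and \ref{thmATW}.
\end{proof}

\end{document}
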